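# The moduli space of smooth plane quintics is aspherical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moduli stack of smooth complex plane curves of degree five is an orbifold $K(\pi,1)$. We also show that it carries a complex hyperbolic metric whose completion parametrises Hacking's normal stable pairs, and that the completion of its universal cover is a CAT($-1$) space.

## 1. Introduction

This article concerns the homotopy type of the space $U_d\subset \mathbf P(\mathrm{Sym}^d\mathbf C^3)$ of smooth plane curves of degree $d$, and of the moduli stack $\mathcal Q_d=[U_d/\mathrm{PGL}_3]$. We show that the universal cover of $\mathcal Q_5$ is contractible.

The study of the fundamental group of $U_d$ was proposed by Dolgachev and Libgober [DL]. Lönne [Lön] gave a presentation of this group, and Carlson and Toledo [CT] studied its representations on the cohomology of cyclic covers. For $d=5$, Gorinov [Gor] computed the real cohomology of $U_5$, and Salter [Sal] determined the image of $\pi_1(U_5)$ in the mapping class group.

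The basic question on the higher homotopy groups is whether $\mathcal Q_d$ is aspherical. For $d=3$ this is classical. For $d=4$ it was obtained by Harris [Har], using that $\mathcal Q_4$ is the complement of the hyperelliptic divisor in $\mathcal M_3$. Degree five is the first case in which plane curves are special in their genus, and as far as we know it has remained open.

**Theorem 1.1.** *The universal cover of the orbifold $\mathcal Q_5$ is contractible.*

**Corollary 1.2.** *Let $\Gamma=\pi_1(\mathcal Q_5)$. Then $\pi_i(U_5)\cong\pi_i(\mathrm{SU}(3))$ for $i\ge2$, the group $\pi_1(U_5)$ is a central extension of $\Gamma$ by $\mathbf Z/3$, and $H^i(\Gamma;\mathbf Q)=0$ for $i>0$.*

Theorem 1.1 comes from the following geometric statement.

**Theorem 1.3.** *The orbifold $\mathcal Q_5$ has a complex hyperbolic metric whose completion is the coarse moduli space of stable pairs $(S,C)$ of degree five with $S$ normal. The metric completion of the universal cover of $\mathcal Q_5$ is CAT($-1$).*

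The idea of deducing asphericity from the curvature of a completed universal cover is due to Allcock [All1, All2]. It has been applied to cubic surfaces [All1, ACT], whose moduli space is the complement of an orthogonal arrangement in a ball quotient. Two things change for quintics.

First, the cone angle along the nodal divisor is $4\pi/5$, so the period map is not an open embedding into a ball quotient. What we obtain is a cone manifold, as in Thurston's work [Thu].

Second, the transversal singularities are flat Kähler cones over Coxeter arrangements of rank up to eight. That their completed universal covers are CAT(0) is an instance of the ramification conjecture of Panov and Petrunin; see [PP1] for complex dimension two and [PP2] for recent progress on braid arrangements. We prove the cases that we need, by decreasing the cone angles and showing that the links contract.

The paper is organised as follows. In Section 2 we introduce the flat cones and construct the contraction, which rests on the inequality of Proposition 2.3. In Section 3 we deduce curvature bounds, first for flat and then for complex hyperbolic cones. In Section 4 we show that these cones are the local models for the periods of quintics, and that the non-normal stable pairs are at infinite distance. Section 5 contains the proofs of the results above.

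## 2. Flat cones over Coxeter arrangements

### 2.1. The potentials

Let $W$ be a Weyl group of type $A_n$ ($n\ge1$), $B_n$ ($n\ge2$) or $D_n$ ($n\ge4$), acting on $V=\mathbf C^n$. Let $V^\circ$ be the complement of the mirrors. For a mirror $H$, let $\alpha_H$ be an equation and $\pi_H$ the orthogonal projection onto $H^\perp$. Fix $W$-invariant numbers $c_H>0$ with $\sum c_H\pi_H=\mathrm{id}$. If $n\ge2$ then $c_H<1$. On $T_xV^\circ$ put
$$v\circ w=\sum_H c_H\frac{\alpha_H(v)}{\alpha_H(x)}\,\pi_Hw .$$
This product is commutative, and the Euler field $E$ is its unit. For $0<\kappa<1$ we write
$$\beta=1-\kappa,\qquad k_H=\kappa c_H,\qquad \nabla_vw=\partial_vw-\kappa\, v\circ w .$$
This is the Dunkl connection of [CHL].

Define functions $y_0,\dots,y_n$ on $V$ and weights $\mu_0,\dots,\mu_n$ as follows.

- In type $A_n$, put $y_i=x_i$ and $\mu_i=k_H/2$.
- In types $B_n$ and $D_n$, put $y_0=0$, and $y_i=x_i^2$, $\mu_i=\mu$ for $i\ge1$. Here $2\mu$ is the weight $k_H$ of $x_i=\pm x_j$, and $2\mu_0+2\mu-1$ is the weight of $x_i=0$, taken to be zero in type $D_n$.

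The $\mu_i$ are positive for $0<\kappa\le1$. The number $b=1-\sum\mu_i$ equals $\beta$ in type $A$ and $\beta/2$ otherwise. Let $\tau$ have the Dirichlet distribution with parameters $\mu_i$ on the simplex $\sum\tau_i=1$, and set
$$\rho=\rho_\kappa=\mathbf E\big[Q_\tau^{\,b}\big],\qquad Q_\tau=\sum_{i<j}\tau_i\tau_j|y_i-y_j|^2. \tag{2.1}$$
Then $\rho(\lambda x)=|\lambda|^{2\beta}\rho(x)$. Subscripts $v$ and $\bar v$ will denote holomorphic and antiholomorphic derivatives. Let $V'\subset V^\circ$ be the set where the $y_i$ are distinct.

**Lemma 2.1.** *On $V^\circ$ we have*
$$\rho_{vw}+\kappa\,\rho_{v\circ w}=0, \tag{2.2}$$
*and $h(v,w)=\rho_{v\bar w}$ is a flat Kähler metric with connection $\nabla$. On $V'$ we have $\rho=e^{\beta\chi}$, where $\chi$ is smooth in $(\kappa,x)$ up to $\kappa=1$, and*
$$h=\rho\,\big(\beta^2|\partial\chi|^2+\beta\,\partial\bar\partial\chi\big). \tag{2.3}$$
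*The form $\partial\bar\partial\chi$ is positive definite on $V/\mathbf CE$ for $0<\kappa\le1$.*

*Proof.* Feynman's formula $\prod a_i^{-\mu_i}=\mathbf E(\sum\tau_ia_i)^{b-1}$, applied to $a_i=|z-y_i|^2$, gives
$$\frac\pi b\,\rho=\lim_{R\to\infty}\int_{|z|<R}\Big(|z|^{2b-2}-\prod|z-y_i|^{-2\mu_i}\Big)\,dA(z).$$
The integrand satisfies $(y_i-y_j)f_{y_iy_j}=\mu_jf_{y_i}-\mu_if_{y_j}$ for $i\ne j$. In the coordinates $x_i$ these are the equations (2.2) for $v=e_i$, $w=e_j$. The equations with $i=j$ follow by homogeneity.

Applying $\bar\partial$ to (2.2) shows that $h$ is $\nabla$-parallel. On $V'$ it is positive definite, because each $Q_\tau^b$ is strictly plurisubharmonic. Being parallel, it extends to a metric on $V^\circ$. Its Chern connection is holomorphic, hence flat.

On $V'$, the function $Q_\tau$ is $\sum_{i<j}\tau_i\tau_j$ times a convex combination of the positive numbers $|y_i-y_j|^2$. So $\rho$ is smooth up to $\kappa=1$, where it equals $1$. Thus $\chi$ is smooth, and (2.3) gives the positivity for $\kappa<1$. For $\kappa=1$ it follows from $\chi=(b/\beta)\,\mathbf E\log Q_\tau$. ∎

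Since $\nabla E=\beta\,\mathrm{id}$, writing $E/\beta$ in a parallel unitary frame gives a multivalued local isometry $F:V^\circ\to\mathbf C^n$ with $|F|^2=\rho$. Its components span the same space as the Lauricella integrals $\int\prod(z-y_i)^{-\mu_i}dz$ over compact twisted cycles [DM, CHL].

The weights of $\nabla$ at all irreducible intersections of mirrors lie in $(0,\kappa]$, so the following applies.

**Proposition 2.2** ([dBP, Theorems 1.1, 1.2 and 1.4]). *The completion of $(V^\circ,h)$ is $V$ with a polyhedral cone metric, and the holonomy is irreducible. Near a point $x$, the metric is holomorphically isometric to the product of a flat $\mathbf C^m$ with the cones attached to the irreducible factors of the stabiliser $W_x$, with the same weights $k_H$.*

The cone angles $2\pi(1-k_H)$ are less than $2\pi$, so $V$ is an Alexandrov space of non-negative curvature. By [Pet], a shortest path between two points of $V^\circ$ stays in $V^\circ$.

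### 2.2. An inequality for the second derivatives

**Proposition 2.3.** *At every point of $V^\circ$ and for every $v\in V$, we have $\beta\,|\rho_{vv}|\le\kappa\,\rho_{v\bar v}$.*

For the function $|t-s|^{2\beta}$ of one complex variable $t$ this is an equality. We will write the restriction of $\rho$ to a line as a positive superposition of such functions. The positivity is a variant of the area theorem for univalent functions.

*Proof.* We may assume that $n\ge2$, that $v\in V^\circ$, and that the line $x+tv$ meets the mirrors at distinct points $t_H$. Put $u(t)=\rho(x+tv)$ and $q=u_{t\bar t}=h(v,v)$. By Proposition 2.2, near $t_H$ we have $u=u_1+|t-t_H|^{2-2k_H}u_2$ with $u_1,u_2$ smooth, and $h$ is bounded below by a Euclidean metric. At infinity, $h$ is comparable to $|t|^{-2\kappa}$ times a Euclidean metric, and $u_{tt}=O(|t|^{-2\kappa})$.

We first claim that for $s\notin\{t_H\}$,
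$$N(s):=\lim_{\varepsilon\to0}\int_{|t-s|>\varepsilon}\frac{q(s)-q(t)}{|t-s|^{2+2\beta}}\,dA(t)\ \ge 0. \tag{2.4}$$
Take $s=0$. Give the trivial bundle with fibre $V$ over $\mathbf C\setminus\{0,t_H\}$ the metric $|t|^{-2\beta}h$. Its Chern connection $D=\nabla-\beta\,dt/t$ is flat. This bundle has no non-zero holomorphic $L^2$ section. Indeed, such a section is entire, and the metric is of order $|t|^{-2}$ at infinity. Hence the sections $D_tf$, with $f$ smooth and compactly supported, are dense in $L^2$.

In a $\nabla$-parallel frame near $0$, write $v=\sum v_mt^m$ and put $\sigma=\sum v_mt^m/(m-\beta)$. Then $D\sigma=v\,dt/t$. If $\eta$ is a cut-off function equal to $1$ near $0$, then
$$v\,dt/t-D(\eta\sigma)=a\,dt+a'\,d\bar t$$
is a closed $L^2$ form. Closedness gives $\langle a,D_tf\rangle=\langle a',\partial_{\bar t}f\rangle$, and flatness gives $\|D_tf\|=\|\partial_{\bar t}f\|$. By density, $\|a\|\le\|a'\|$. On the other hand, Stokes' theorem gives, for small $\varepsilon$,
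$$\|a\|^2-\|a'\|^2=\int_{|t|>\varepsilon}\frac{q(t)}{|t|^{2+2\beta}}\,dA+\pi\sum_{m\ge0}\frac{|v_m|^2\,\varepsilon^{2(m-\beta)}}{m-\beta}.$$
The right-hand side tends to $-N(0)$, which proves (2.4).

Thus the distribution $(-\Delta)^\beta q$ is non-negative away from the $t_H$. Its value on a bump function of radius $\varepsilon$ around $t_H$ is $O(\varepsilon^{2-2\beta-2k_H})$, which tends to zero because $k_H<\kappa$. So $(-\Delta)^\beta q\ge0$ on $\mathbf C$. Since $q=O(|t|^{-2\kappa})$, the Riesz decomposition theorem [Lan, Chapter I, §6] gives a finite positive measure $\nu$ with
$$q(t)=\int|t-s|^{-2\kappa}\,d\nu(s).$$
Put
$$U(t)=-\frac\kappa\beta\int|t-s|^{-2\kappa}\,\frac{\overline{t-s}}{t-s}\,d\nu(s).$$
Then $\partial_{\bar t}U=\partial_tq=\partial_{\bar t}u_{tt}$ as distributions. Hence $u_{tt}-U$ is entire. It tends to zero at infinity, so $u_{tt}=U$ and $|u_{tt}|\le(\kappa/\beta)\,q$. ∎

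### 2.3. Contracting the links

We now fix the $c_H$ and let $\kappa$ vary in an interval $[\kappa_0,1)$ with $\kappa_0>0$. A dot denotes $\partial/\partial\kappa$.

**Lemma 2.4.** *For each $R$ there is a constant $C$, independent of $\kappa$, such that $\dot h\ge-(C/\beta)\,h$ on $\{x\in V^\circ:|x|\le R\}$.*

*Proof.* On a compact subset of $V'$ this follows by differentiating (2.3). Here one uses that $\dot\chi$ is invariant under scaling, so that $|\partial\dot\chi|^2$ and $\partial\bar\partial\dot\chi$ are bounded by a multiple of $\partial\bar\partial\chi$.

Write $\dot h=h(A\,\cdot,\cdot)$. Differentiating the Chern connection gives $\nabla_vA=-v\,\circ$. Hence $A$ is pluriharmonic in a parallel frame, and $-\lambda_{\min}(A)$ is plurisubharmonic.

Restrict to a general line $x+tv$. Near $t_H$, let $P$ be the parallel projection onto the cone factor in Proposition 2.2. It is holomorphic, and equals $\pi_H$ at $t_H$. So $v\circ{}-c_HP/(t-t_H)$ is holomorphic, and its $h$-norm is $O(|t-t_H|^{-k_H})$. It follows that $A+c_H\log|t-t_H|^2\,P$ is bounded. In particular $-\lambda_{\min}(A)$ is bounded above near $t_H$, and extends subharmonically.

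Fix $v\in V'$ and $r$ so large that all $x+tv$ with $|x|\le R$ and $|t|=r$ lie in $V'$. The maximum principle on the disc $|t|\le r$ completes the proof. ∎

Identify $\Sigma=V^\circ/\mathbf R_{>0}$ with the link $\{\rho_\kappa=1\}$, and let $g_\kappa$ be the induced metric. By (2.3), $h\to0$ at any point of $V'$ as $\kappa\to1$. The connections converge and $\rho\to1$, so
$$g_\kappa\to0\ \text{ locally uniformly on }\Sigma\text{ as }\kappa\to1. \tag{2.5}$$

**Proposition 2.5.** *There are vector fields $\xi_\kappa$ on $\Sigma$ with $\sup|\xi_\kappa|_{g_\kappa}=O(\beta^{-1/2})$, whose flow consists of diffeomorphisms $\Phi_{\kappa,\kappa'}$ of $\Sigma$ satisfying*
$$(\beta'/\beta)^2\,g_\kappa\ \le\ \Phi_{\kappa,\kappa'}^*\,g_{\kappa'}\ \le\ g_\kappa\qquad(\kappa\le\kappa'<1,\ \ \beta'=1-\kappa').$$

*Proof.* Put $\varphi=\dot\rho$ and consider the field $\zeta=-\frac14\operatorname{grad}\varphi$ on $V^\circ$. Differentiating (2.2) shows that the $(2,0)$-part of the covariant Hessian of $\varphi$ is $\rho_{vv}/\kappa$. Thus
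$$\operatorname{Hess}\varphi(v,v)=2\dot h(v,v)+\tfrac2\kappa\operatorname{Re}\rho_{vv},\qquad(\dot h+\mathcal L_\zeta h)(v,v)=-\tfrac1\kappa\operatorname{Re}\rho_{vv}. \tag{2.6}$$
By Proposition 2.3, the last expression has absolute value at most $h(v,v)/\beta$.

Let $r=\sqrt\rho$. Differentiating the homogeneity of $\rho$ gives $r\partial_r\varphi=2\varphi-2\rho/\beta$, and therefore $\dot\rho+\zeta\rho=\rho/\beta$. So the flow preserves $\beta\rho$, and the logarithmic derivative of $h/\rho$ along it lies between $-2/\beta$ and $0$. Modulo radial fields $\zeta$ is scale invariant, so it induces a field $\xi_\kappa$ on $\Sigma$. The stated inequalities hold wherever the flow is defined.

*The flow is complete.* Let $x(\kappa)$ be a trajectory of $\zeta$ on $[\kappa_1,\kappa_2)$, with $\kappa_2<1$. It is bounded, because $\beta\rho$ is constant along it. For a reflection $s\in W$, the curve $sx(\kappa)$ is also a trajectory. Let $\delta(\kappa)$ be the distance between $x(\kappa)$ and $sx(\kappa)$ in the metric $h_\kappa$.

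A shortest path between these points lies in $V^\circ$, so it can be flowed backwards for a short time. By (2.6) this gives $\delta(\kappa-\varepsilon)\le e^{C\varepsilon}\delta(\kappa)$ for small $\varepsilon>0$, with $C$ depending only on $\kappa_2$. Lemma 2.4 gives $\delta(\kappa)\le\liminf_{\kappa'\downarrow\kappa}\delta(\kappa')$. Together these show that $e^{C\kappa}\delta(\kappa)$ is non-decreasing. By Lemma 2.4 again, the $h_{\kappa_2}$-distance between $x(\kappa)$ and $sx(\kappa)$ is bounded below. So $x(\kappa)$ stays away from every mirror, and the trajectory extends.

The flow map $V^\circ\to V^\circ$ is now an injective local diffeomorphism. It is Lipschitz and $W$-equivariant, so it extends to $V$ and sends mirrors into mirrors. It also multiplies $\rho$ by a constant. Hence it is proper on $V^\circ$, and so it is a diffeomorphism.

*The speed.* Let $f$ be the restriction of $\varphi$ to the link, so that $\xi_\kappa=-\frac14\operatorname{grad}f$. On the Euclidean unit sphere we have $C^{-1}\min\tau_i^2\le Q_\tau\le C$. By (2.1) and Jensen's inequality, $|\log\rho|\le C\beta$ there. So the links lie in a fixed annulus, on which (2.1) shows that $\varphi$ is bounded independently of $\kappa$.

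Along a unit speed geodesic of the link, $f''=\operatorname{Hess}\varphi-\partial_r\varphi\ge-C/\beta$, by (2.6) and Lemma 2.4. A geodesic that reaches a mirror develops to a great circle meeting the fixed space of a non-trivial holonomy transformation. These spaces are countably many proper complex subspaces, so almost every geodesic is defined for all time. On such a geodesic, $f'^2\le2(C/\beta)(\sup f-\inf f)$. The bound follows by continuity. ∎

## 3. Curvature of the completed universal covers

### 3.1. Flat cones

Call a loop *shrinkable* if it can be contracted through loops whose lengths are bounded by a number less than $2\pi$. The following lemma goes back to Bowditch [Bow] for compact spaces.

**Lemma 3.1.** *Let $L$ be a complete length space which is locally CAT(1).*

1. *A shrinkable loop of length $\ell$ can be contracted through loops of length at most $\ell$.*
2. *If every loop of length less than $2\pi$ is shrinkable, then $L$ is CAT(1).*

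*Proof.* Part (2) is the globalisation theorem of [AKP, Chapter 9], and part (1) comes from its proof, which we recall. Suppose that a loop of length at most $\ell'<2\pi$ is majorised by a convex spherical domain. This domain lies within distance $\ell'/4<\pi/2$ of one of its points, with image $p\in L$.

The lifting theorem of [AKP, Chapter 9] gives a locally distance-preserving map from a CAT(1) space to $L$, along which all paths from $p$ of length less than $\pi/2$ lift. Hence all nearby loops lift to loops, and those of length less than $2\pi$ are majorised by Reshetnyak's theorem. Along a compact homotopy the required closeness is uniform. So every shrinkable loop is majorised, and contracting the domain radially proves (1). ∎

**Theorem 3.2.** *For $0<\kappa<1$, the completion $X$ of the universal cover of $(V^\circ,h_\kappa)$ is CAT(0).*

*Proof.* The space $X$ is the Euclidean cone over the completion $L_\kappa$ of the universal cover $(\widetilde\Sigma,g_\kappa)$. By Berestovskii's theorem [BH, II.3.14], we must show that $L_\kappa$ is CAT(1). For $n=1$ it is a line, and we argue by induction on $n$.

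Let $x\in V$ be non-zero. The local fundamental group of $V^\circ$ at $x$ injects into $\pi_1(V^\circ)$, because it maps isomorphically to the fundamental group of the complement of the mirrors through $x$. By Proposition 2.2 and induction, $X$ is locally CAT(0) away from its vertex. So every $L_\kappa$ is locally CAT(1).

The maps $\Phi_{\kappa,\kappa'}$ lift to bi-Lipschitz homeomorphisms $L_\kappa\to L_{\kappa'}$ which do not increase length. Let $\gamma$ be a loop in $L_\kappa$ of length $\ell<2\pi$. After modifying it inside small CAT(1) balls, we may assume that it is a piecewise smooth loop in $\widetilde\Sigma$.

If $\Phi_{\kappa,\kappa'}\gamma$ is shrinkable and $\ell\beta/\beta'<2\pi$, then $\gamma$ is shrinkable, by Lemma 3.1(1) and Proposition 2.5. Any $\kappa'<1$ can be reached in finitely many such steps. It therefore suffices to find one $\kappa'$ for which $\Phi_{\kappa,\kappa'}\gamma$ is shrinkable.

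Choose $\varepsilon$ with $\ell+4\varepsilon<2\pi$. After flowing $\gamma$ forwards, we may assume that $\int_\kappa^1\sup|\xi_s|\,ds\le\varepsilon$. Fix a piecewise smooth contraction of $\gamma$ in $\widetilde\Sigma$. By (2.5) there is $\kappa'$ such that all loops in this contraction have $g_{\kappa'}$-length at most $\varepsilon$. Consider the annulus
$$G(s,\theta)=\Phi_{s,\kappa'}(\gamma(\theta)),\qquad\kappa\le s\le\kappa',$$
which joins $\Phi_{\kappa,\kappa'}\gamma$ to $\gamma$ in $L_{\kappa'}$. Since $\Phi_{s,\kappa'}$ does not increase length, each track $G(\cdot,\theta)$ has length at most $\varepsilon$.

Divide the circle into arcs $I$ such that every $G(s,I)$ has length at most $\varepsilon$, and move the loop across the annulus one arc at a time. An intermediate loop consists of part of $\Phi_{\kappa,\kappa'}\gamma$, part of $\gamma$, one arc $G(s,I)$, and at most three pieces of tracks. These pieces run twice through the interval $[\kappa,\kappa']$ in total, so their combined length is at most $2\varepsilon$. The loop has length at most $\ell+4\varepsilon$. Thus $\Phi_{\kappa,\kappa'}\gamma$ is shrinkable, and Lemma 3.1(2) applies. ∎

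### 3.2. Complex hyperbolic cones

Let $X$ now be a product of a flat $\mathbf C^m$ with finitely many of the cones of Theorem 3.2. It is a CAT(0) cone with a developing map $F$, and $|x|=|F(x)|$ is the distance to the vertex. Multiplication of $F$ by $e^{i\theta}$ lifts to isometries $R_\theta$ of $X$.

On the regular part of $\mathbb B(X)=\{|x|<1\}$, consider the complex hyperbolic metric $-\partial\bar\partial\log(1-|F|^2)$. It is locally bi-Lipschitz to the flat metric, and $|x|=1$ is at infinite distance. So its completion is a length metric $d$ on $\mathbb B(X)$.

**Proposition 3.3.** *The space $(\mathbb B(X),d)$ is CAT($-1$).*

*Proof.* Write $|xy|$ for the distance in $X$, and $\langle x,y\rangle=\frac12(|x|^2+|y|^2-|xy|^2)$. Since $X$ is a CAT(0) cone, the function $\langle x,\cdot\rangle$ is concave and $|x|$-Lipschitz. Define $D$ by
$$\cosh D(x,y)=\max_{|\theta|\le\pi/2}\ \frac{\cos\theta-\langle x,R_\theta y\rangle}{\sqrt{(1-|x|^2)(1-|y|^2)}}. \tag{3.1}$$
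Taking $\theta=0$ shows that the maximum exceeds $1$ if $x\ne y$. For $x=y$ it equals $1$ and is attained only at $\theta=0$, because $\langle x,R_\theta x\rangle\ge|x|^2\cos\theta$. The maximum is never attained at $\pm\pi/2$, since $\theta\mapsto\langle x,R_\theta y\rangle$ has Lipschitz constant $|x||y|<1$.

It is convenient to use homogeneous coordinates. A pair $(a,z)\in\mathbf C\times X$ with $|a|>|z|$, together with a choice of $\arg a$, represents the point $|a|^{-1}R_{-\arg a}z$. Let $\ell=D(x,y)$, with the maximum attained at $\theta_0$. Represent $x$ and $y$ by pairs $(a_0,z_0)$ and $(a_1,z_1)$, with $|a_i|^2-|z_i|^2=1$ and arguments $0$ and $\theta_0$. For $\lambda_0,\lambda_1\ge0$ put
$$a=\lambda_0a_0+\lambda_1a_1,\qquad z=\lambda_0z_0+\lambda_1z_1,$$
where the second sum is formed in the cone over the geodesic $[z_0,z_1]$. For $p\in\mathbb B(X)$, consider
$$\max_{|\theta+\arg a|\le\pi/2}\big(\operatorname{Re}(e^{i\theta}a)-\langle R_{-\theta}p,z\rangle\big).$$
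For fixed $\theta$ the expression is convex and homogeneous in $(\lambda_0,\lambda_1)$. The maximum is attained in the interior of the range, so it is convex and homogeneous as well.

Take $\lambda_0=\sinh(\ell-t)/\sinh\ell$ and $\lambda_1=\sinh t/\sinh\ell$. Then $|a|^2-|z|^2=1$, and the point $\gamma_t$ represented by $(a,z)$ satisfies
$$\cosh D(p,\gamma_t)\le\frac{\sinh(\ell-t)\cosh D(p,x)+\sinh t\,\cosh D(p,y)}{\sinh\ell}. \tag{3.2}$$
If we had $D(p,x)<t<\ell-D(p,y)$, the right-hand side would be less than $1$. So $D$ satisfies the triangle inequality. Taking $p=x$, $y$ and $\gamma_s$ in (3.2) shows that $\gamma$ is a geodesic. Then (3.2) is the CAT($-1$) inequality for $D$.

It remains to prove that $D=d$. Both are length metrics inducing the same topology, so it suffices to show that $D(x,y)/d(x,y)\to1$ when $x$ and $y$ tend to a common point. At the vertex, (3.1) and the bound $|x\,R_\theta y|\le|xy|+|\theta||y|$ give $D(x,y)=(1+o(1))|xy|$. The same estimate holds for $d$.

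Near any other point, only small $\theta$ matter in (3.1). By Proposition 2.2, we may compute $D$ and $d$ near a point $(z_0,0)$ of another product $\mathbf C^{m'}\times X'$ of the same kind. The group $U(1,m')$ acts on the homogeneous coordinates in $\mathbf C\times\mathbf C^{m'}$. Locally it preserves both $D$ and $d$, and it moves $(z_0,0)$ to the vertex. ∎

## 4. Periods of plane quintics

### 4.1. The period map

Let $C=\{f=0\}$ be a smooth quintic, and put
$$\Omega=f^{-3/5}\,(x\,dy\wedge dz+y\,dz\wedge dx+z\,dx\wedge dy).$$
This is a form on $\mathbf P^2\setminus C$ with values in a rank one local system $\mathbb L$ of order five. The space $\mathbb H=H^2(\mathbf P^2\setminus C;\mathbb L)$ is an eigenspace in the primitive cohomology of the surface $w^5=f$, as in [CT].

Let $R$ be the Jacobian ring of $f$. By Griffiths' residue calculus [Gri1], the pieces $\mathbb H^{2,0}$, $\mathbb H^{1,1}$ and $\mathbb H^{0,2}$ are $wR_0$, $wR_5$ and $wR_{10}$. Their dimensions are $1$, $12$ and $0$. So the Hermitian intersection form $\langle\cdot,\cdot\rangle$ on $\mathbb H$ has signature $(1,12)$, and the class $\Pi$ of $\Omega$ is a positive vector.

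The line $\mathbf C\Pi$ defines a multivalued map from $\mathcal Q_5$ to the complex ball of dimension $12$. Its differential is, up to a constant, the multiplication $R_5\otimes wR_0\to wR_5$, which is an isomorphism. We give $\mathcal Q_5$ the pulled-back complex hyperbolic metric.

### 4.2. Stable pairs and their singularities

A *stable pair of degree five* is a $\mathbf Q$-Gorenstein degeneration $(S,C)$ of the plane with a quintic, such that $5K_S+3C\sim0$ and, for small $\epsilon>0$, the pair $(S,(\frac35+\epsilon)C)$ is semi log canonical with ample log canonical class.

**Theorem 4.1** (Hacking [Hac, §§3, 7–9, 11]).

1. *Stable pairs of degree five form a smooth proper Deligne–Mumford stack $\mathcal P$, containing $\mathcal Q_5$ as a dense open substack.*
2. *The pairs with $S$ non-normal form a smooth closed substack $\mathcal N$. Such an $S$ consists of two components meeting in a double curve.*
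3. *If $S$ is normal, then it is $\mathbf P^2$, $\mathbf P(1,1,4)$, $X_{26}\subset\mathbf P(1,2,13,25)$ or $\mathbf P(1,4,25)$. The deformation space of $(S,C)$ maps smoothly onto the product of the $\mathbf Q$-Gorenstein deformation spaces of the singularities of $S$.*
4. *At a smooth point of a normal $S$, the curve $C$ is smooth or has a singularity $A_1,\dots,A_8$, $D_4$ or $D_5$. At a point $\frac14(1,1)$ it is given by $x^2=y^2$ or $x^2=y^6$. It does not pass through a point $\frac1{25}(1,4)$.*

Put $\mathcal M=\mathcal P\setminus\mathcal N$. By a *bad point* of a pair in $\mathcal M$ we mean a singular point of $S$ or of $C$. The versal deformations of the bad points are listed in Table 1. The third row is the $\pm1$-equivariant deformation of a simple boundary singularity [AGV, §17].

| Type | Surface | Curve | Polynomial | $\mu_0$ | $\kappa$ |
|---|---|---|---|---|---|
| $A_n$, $n\le8$ | $\mathbf C^2$ | $y^2+P(x)=0$ | $\deg P=n+1$ | $1/10$ | $(n+1)/10$ |
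| $D_n$, $n=4,5$ | $\mathbf C^2$ | $xy^2+2ay+Q(x)=0$ | $P=xQ-a^2$, $\deg P=n$ | $2/5$ | $(n-1)/5$ |
| $B_n$, $n=1,2$ | $\{uv=w^2+P(v^2)\}/\pm1$ | $u=0$ | $\deg P=n$ | $7/10$ | $(n+2)/5$ |
| $B_1$ | $\{uv=w^5+\lambda\}/(\mathbf Z/5)$ | empty | | | $3/5$ |

*Table 1. The local models. The polynomial $P$ is monic, and in the first row its roots sum to zero.*

In each row the base is $\Lambda=V/W$ for the Weyl group of the given type, where $B_1=A_1$. The fibres without bad points lie over $\Lambda^\circ=V^\circ/W$. We use the cone of Section 2.1 with the listed parameters and $\mu_i=1/10$ for $i\ge1$. In every case $\kappa<1$.

Let $M_\lambda$ be the complement of the curve in the fibre over $\lambda$. Let $\Omega_0$ be the standard $2$-form on the surface, multiplied by the equation of the curve to the power $-3/5$. We again write $\mathbb L$ for its local system. All these families are quasi-homogeneous, so the affine fibres may be replaced by Milnor fibres.

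**Lemma 4.2.** *For each model, the complement of the curve in the link of the bad point has no homology with coefficients in $\mathbb L^\vee$. For $\lambda\in\Lambda^\circ$, the space $H_2(M_\lambda;\mathbb L^\vee)$ has dimension $n$. The vector $G(\lambda)$ of periods of $\Omega_0$ equals the map $F$ of Section 2.1, up to a linear isomorphism.*

*Proof.* For the plane curve singularities, the first claim follows from the Wang sequence, because no eigenvalue of the Milnor monodromy is a primitive fifth root of unity. Indeed, for $A_n$ such an eigenvalue requires $10\mid n+1$, and for $D_4$ and $D_5$ the eigenvalues have order dividing $3$ and $8$.

In the third row, let the circle act on $(u,v,w)$ with weights $(2n-1,1,n)$. Then $\Omega_0$ has weight $(3-n)/5\notin\mathbf Z$, so $\mathbb L$ is non-trivial on all orbits. In the last row, $\mathbb L$ is a non-trivial local system on a lens space.

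The monodromy of $\mathbb L$ around the curve is non-trivial too. Hence homology and Borel–Moore homology of the affine surface $M_\lambda$ agree, and are concentrated in degree two. The dimension is the Euler characteristic of $M_\lambda$. This is the Milnor number in the first two rows, $\frac12(2-(2-2n))$ in the third, and $1$ in the last.

Integrating $\Omega_0$ over a Pochhammer cycle in $y$, or in $w$, gives non-zero multiples of
$$P(x)^{-1/10}dx,\qquad x^{-2/5}P(x)^{-1/10}dx,\qquad z^{-7/10}P(z)^{-1/10}dz\quad(z=v^2)$$
in the first three rows. So the $n$ independent Lauricella integrals are periods, and they span all periods. In the last row the period is a non-zero multiple of $\lambda^{1/5}$. ∎

The next lemma is a normal form of the kind studied by Kostov and Lando [KL]. We prove it by Moser's method.

**Lemma 4.3.** *Let $u$ be a holomorphic unit near the origin of the total space of a model, depending holomorphically on a parameter $t$. Then the periods of $u\Omega_0$ are $G(\psi(t,\lambda))$, where $\psi$ is holomorphic and each $\psi(t,\cdot)$ is a local automorphism of $(\Lambda,0)$ preserving the components of the discriminant.*

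*Proof.* For a holomorphic function $a$, let $G_a$ be the vector of periods of $a\Omega_0$. It has the same monodromy as $G$.

Over a general point of the discriminant, with local equation $\delta=0$, the fibre has one bad point, and its model has rank one. By Lemma 4.2 and Mayer–Vietoris, the homology of a nearby fibre splits into a constant part and one vanishing cycle. Scaling the vanishing cycle shows that its period is $O(|\delta|^\theta)$, where $\theta=(1-k_H)/2$. In this basis we therefore have $G_a=(\delta^\theta f_1,f_2,\dots,f_n)$ with holomorphic $f_i$.

The Jacobian of $G$ is $\delta^{\theta-1}$ times a unit, by Proposition 2.2. Hence $J_a=\det dG_a/\det dG$ is single-valued and holomorphic in codimension one, and so holomorphic. Using the $\mathbf C^*$-action to approach the origin gives $J_a(0)=a(0)^n$.

A constant factor can be absorbed by the $\mathbf C^*$-action, so assume that $u=1$ at the origin for $t=0$. Put $u_s=1+s(u-1)$ for $0\le s\le1$. Then $J_{u_s}$ is a unit, and
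$$-(dG_{u_s})^{-1}\,G_{u-1}$$
is a single-valued vector field on $\Lambda^\circ$ near $0$. By the local form above, it is holomorphic and tangent to the discriminant at its general points. By Hartogs' theorem this holds everywhere. Such a field lifts to a $W$-equivariant field on $V$, so it vanishes at $0$. Its flow $\psi_s$ satisfies $G_{u_s}\circ\psi_s=G$, and we take $\psi=\psi_1^{-1}$. ∎

### 4.3. The local structure of the metric

**Proposition 4.4.** *Let $(T,0)$ be the deformation space of a pair $(S,C)$ in $\mathcal M$, with bad points $p$. There is a local biholomorphism*
$$\Psi=(z,(\psi_p)):(T,0)\to\Big(\mathbf C^m\times\prod_p\Lambda_p,\,0\Big)$$
*which identifies the locus $T^\circ$ of smooth plane quintics with $\mathbf C^m\times\prod\Lambda_p^\circ$, and the metric with $-\partial\bar\partial\log(1-|z|^2-\sum\rho_p)$.*

*Proof.* Let $\Omega$ be a fifth root of a generator of $\omega^{[5]}(3C)$ over $T$. Near $p$, the family is induced from its model by a map $s_p:T\to\Lambda_p$, and $\Omega$ is a unit times $\Omega_0$. Away from the bad points, the family is topologically trivial.

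By Lemma 4.2 and Mayer–Vietoris, we get a decomposition $\mathbb H=\mathbb H_0\oplus\bigoplus_p\mathbb H_p$ over $T^\circ$. It is orthogonal, since the corresponding cycles have disjoint supports. The summand $\mathbb H_0$ is constant, and the component $\Pi_0$ is holomorphic on $T$.

By Lemma 4.3, $\Pi_p=G_p\circ\psi_p$, where $\psi_p(t)=\psi(t,s_p(t))$. As the holonomy of the model is irreducible, $\langle\Pi_p,\Pi_p\rangle$ is a constant multiple of $\rho_p\circ\psi_p$. In particular it tends to zero at $0$. Fatou's lemma, applied to $\langle\Pi,\Pi\rangle=\int|\Omega|^2$, then shows that $\Pi_0(0)$ is a positive vector. So every $\mathbb H_p$ is negative definite. After rescaling $\Omega$ and the $\psi_p$, we may write $\Pi_0=(1,z)$ with $z(0)=0$ and
$$\langle\Pi,\Pi\rangle=1-|z|^2-\sum\rho_p\circ\psi_p .$$
This defines a holomorphic map $\Psi$ between germs of dimension $12$, which is a local isometry on $T^\circ$. We must show that its Jacobian $J$ does not vanish.

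Let $\delta_{p,i}$ be equations for the components of the discriminant in $\Lambda_p$, with exponents $\theta_{p,i}$ as in Lemma 4.3. Up to a positive continuous factor, the volume density of the metric on $T^\circ$ is
$$|J|^2\prod_{p,i}|\delta_{p,i}\circ s_p|^{2\theta_{p,i}-2}.$$
By openness of versality, the $\mathbf Q$-divisor defined by the product does not depend on the chart. Hence the divisors of the functions $J$ glue to a divisor on $\mathcal M$, supported outside $\mathcal Q_5$.

By Theorem 4.1, there are three irreducible divisors in $\mathcal M\setminus\mathcal Q_5$. They are the closures of the loci of singular plane quintics, of pairs on $\mathbf P(1,1,4)$, and of pairs on $X_{26}$. It is enough to prove that $J\ne0$ at one point lying on all three.

Take $S=\mathbf P(1,4,25)$ with coordinates $x,y,w$, and let $C$ be the curve $w^2=x^2P(x^4,y)$. Here $P$ is a binary form of degree $12$, monic in $y$, with one double root and ten simple roots. The bad points are a node and the two singular points of $S$. The map $(s_p):T\to\mathbf C^3$ is a submersion, by Theorem 4.1(3) and because the node can be smoothed by varying $P$. So this pair lies on all three divisors, and $(\psi_p)$ is a submersion whose zero fibre has dimension $9$.

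The polynomials $P$ with one double root, taken modulo affine substitutions in $y$, form a $9$-dimensional family which maps to this fibre. In the chart $x=1$ we have $\Omega=(w^2-P)^{-3/5}dy\wedge dw$. Hence the integrals $\int P(1,y)^{-1/10}dy$ are among the components of $\Pi_0$. They are the Lauricella periods for ten weights $\frac1{10}$, one weight $\frac2{10}$, and the weight $\frac8{10}$ at infinity. Their ratios are local coordinates on the family [DM, §3]. Thus $z$ is étale on the zero fibre, and $J(0)\ne0$. ∎

The metric of $\mathcal Q_5$ therefore extends to a length metric on the coarse space $|\mathcal M|$, inducing its usual topology. The cone angle is $4\pi/5$ along the nodal divisor, and $2\pi/5$ along the other two.

### 4.4. Completeness

The following argument adapts Griffiths' proof of the properness of period maps [Gri2, §9]. We cannot appeal to discreteness of the monodromy, and use a Busemann function instead.

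**Proposition 4.5.** *The metric space $|\mathcal M|$ is complete.*

*Proof.* Blowing up $\mathcal N$ does not change $\mathcal M$, so we may assume that $\mathcal N$ is a smooth divisor. Let $\pi:\widetilde{\mathcal P}\to\mathcal P$ be a composition of blow-ups in smooth centres outside $\mathcal Q_5$, after which the complement of $\mathcal Q_5$ is a normal crossing divisor. Put $Z=\pi^{-1}(\mathcal N)$. For a local branch $D$ of $Z$, let $N_D$ be the logarithm of the unipotent part of the monodromy on $\mathbb H$. Only two Hodge types occur, so $N_D^2=0$ by the monodromy theorem [Sch].

We claim that $N_D\ne0$. Otherwise, after a base change of a disc transversal to $D$, we get a family $(\mathcal S,\mathcal C)$ of stable pairs with trivial monodromy and non-normal central fibre $S_0$. The period map extends over the origin with values in the ball. So $\langle\Pi,\Pi\rangle$ is comparable to $|f(t)|^2$, with $f$ holomorphic on the punctured disc.

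By inversion of adjunction [Kaw], the pair $(\mathcal S,(1-\epsilon)S_0+\frac35\mathcal C)$ is Kawamata log terminal for $0<\epsilon<1$. Thus $|f|^2|t|^{2\epsilon-2}$ is integrable, and $f$ is bounded near $0$. Fatou's lemma gives $\int_{S_0}|\Omega|^2<\infty$. This is impossible, as $\Omega$ has a logarithmic pole along the double curve.

Since the signature is $(1,12)$, it follows that $N_D=\pm i\langle\cdot,e_D\rangle e_D$ for a non-zero isotropic vector $e_D$, unique up to a phase. In a polydisc around a point of $D$, the local monodromy commutes with $N_D$. So the Busemann function
$$f_D=\log\frac{\langle\Pi,\Pi\rangle}{|\langle\Pi,e_D\rangle|^2}$$
is single-valued there. Its gradient is bounded by a universal constant. By the Schwarz lemma, the displacement of the period point under a fixed power of the monodromy tends to zero as we approach $D$. This means that $f_D\to+\infty$.

If two branches $D$ and $D'$ meet, then $N_D$ and $N_{D'}$ commute. So $e_D$ and $e_{D'}$ are proportional, and $f_D-f_{D'}$ is constant. These constants define a class in $H^1(Z;\mathbf R)$. This group equals $H^1(\mathcal N;\mathbf R)$, because the fibres of $\pi$ are connected and simply connected. The class vanishes on the dense Zariski open subset of $\mathcal N$ over which $\pi$ is an isomorphism, since there is only one branch there. As $\mathcal N$ is smooth, the class is zero.

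After adding constants, the $f_D$ therefore glue to a function on the intersection of $\mathcal Q_5$ with a neighbourhood of $\mathcal N$. It has bounded gradient and tends to $+\infty$ at $\mathcal N$. So a path of finite length in $\mathcal Q_5$ cannot have all of its limit points in $\mathcal N$. Since $\mathcal P$ is proper, it has a limit point in $|\mathcal M|$, and it converges to that point. ∎

## 5. The universal cover

*Proof of Theorems 1.1 and 1.3.* The first assertion of Theorem 1.3 is contained in Propositions 4.4 and 4.5.

For each point of $\mathcal M$, choose an orbifold chart $[T/\Gamma_T]$ with $T$ a small metric ball as in Proposition 4.4. The universal cover of $T^\circ$ is the regular part of a ball $X_T$ around the vertex of one of the spaces $\mathbb B(X)$. By Proposition 3.3, $X_T$ is CAT($-1$). The lifts of the elements of $\Gamma_T$ form a group $G_T$ of isometries of $X_T$, with quotient $T/\Gamma_T$.

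If $T'\subset T$ is a small chart around another point, then $\pi_1(T'^\circ)\to\pi_1(T^\circ)$ is injective, as in the proof of Theorem 3.2. So the inclusion lifts to an open embedding $X_{T'}\to X_T$ which is a local isometry.

Let $\mathcal G$ be the groupoid of germs of local isometries of $\bigsqcup X_T$ that commute with the projections to $|\mathcal M|$. Its orbit space is $|\mathcal M|$, which is complete. A general quintic has no automorphisms, and the regular part of a small ball is connected and dense. It follows that every such germ from $X_T$ to itself comes from a unique element of $G_T$. Hence $\mathcal G$ is Hausdorff in the sense of [BH, III.$\mathcal G$.2.10], and its restriction to the regular parts presents the orbifold $\mathcal Q_5$.

We now apply the developability theorem [BH, III.$\mathcal G$.2.15]. It states that a connected, Hausdorff and complete groupoid of local isometries of non-positive curvature is equivalent to an action of a group on a complete simply connected geodesic space $\widehat X$. In our case $\widehat X$ is locally CAT($-1$). By the Cartan–Hadamard theorem it is CAT($-1$), and in particular contractible. Its regular part $\widehat X^\circ$ is a manifold covering $\mathcal Q_5$, and $\widehat X$ is its completion.

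The small balls $O\subset\widehat X$ are contractible and form a basis of the topology. Each $O\cap\widehat X^\circ$ is homotopy equivalent to the universal cover of a product of Coxeter arrangement complements, so it is contractible by Deligne's theorem [Del]. By McCord's criterion [McC, Theorem 6], the inclusion $\widehat X^\circ\to\widehat X$ is a weak homotopy equivalence. Hence $\widehat X^\circ$ is contractible, and it is the universal cover of $\mathcal Q_5$. ∎

*Proof of Corollary 1.2.* The first two statements follow from Theorem 1.1 and the homotopy sequence of the principal $\mathrm{PGL}_3$-bundle $U_5\to\mathcal Q_5$. By [Gor], the space $U_5$ has the Betti numbers of $\mathrm{PGL}_3$. By [PS], we have $H^*(U_5;\mathbf Q)\cong H^*(\mathcal Q_5;\mathbf Q)\otimes H^*(\mathrm{PGL}_3;\mathbf Q)$. So $\mathcal Q_5$ has the rational cohomology of a point, and by Theorem 1.1 so does $\Gamma$. ∎
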